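\documentclass{amsart}

\usepackage{amssymb}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\close}[1]{\overline{#1}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title[Deformations of quotient singularities]{Deformations of quotient
singularities from a symplectic point of view}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{32S30, 32S55, 53D35}

\begin{abstract}
Let $X_0$ be a quotient surface singularity, cyclic or not, or a rational
quasihomogeneous surface singularity with reduced fundamental cycle and at
most four arms. We show that every exact symplectic cobordism from links of
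singularities to the link of $X_0$ comes from a fibre of a deformation of
$X_0$. Balke's decomposition of the Milnor fibres of cyclic quotients
generalizes to all these fibres, smooth or singular. For five arms there is
an exact cobordism which comes from no deformation.
\end{abstract}

\maketitle

\section{Introduction}

Consider the cyclic quotient singularity $\bbC^2/\Gamma(n,q)$, and let
$\frac{n}{n-q}=[a_1,\ldots,a_{e-2}]$. Its smoothing components correspond to
the chains $k\leq a$ representing zero \cite{Christophersen,Stevens}. Balke
\cite{Balke} showed that the Milnor fibre of a smoothing consists of the
product of an annulus with a disk and $\sum(a_i-k_i)$ handles of index $2$,
attached according to a plumbing graph. Lisca \cite{Lisca} classified the
minimal symplectic fillings of the link, and N\'emethi and Popescu-Pampu
\cite{NPP} identified them with the Milnor fibres. By the work of Ohta and Ono
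\cite{OO}, Bhupal and Ono \cite{BO}, and Park, Park, Shin and Urz\'ua
\cite{PPSU}, minimal fillings and Milnor fibres agree for all quotient surface
singularities.

These results concern smooth fibres. A singular fibre gives a cobordism
instead of a filling. By an {\em exact cobordism} we mean a compact connected
$4$--manifold $Z$ with a $1$--form $\lambda$ such that $d\lambda$ is symplectic
and the Liouville field is transverse to $\partial Z$. It leads from the part
of the boundary where the field points inward to the part where it points
outward, and both parts carry the contact structure $\ker\lambda$. Two exact
cobordisms are {\em equivalent} if, after a diffeomorphism, their forms are
joined by a path of such forms. Links of singularities always carry their
canonical contact structures.

Let $X_s\subset\bbC^m$ be a normal affine surface with singular points $p_j$.
The function
\[ \phi_s=\log(1+|z|^2)+\sum_j\log|z-p_j|^2 \]
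is strictly plurisubharmonic on the regular part. For large $\kappa$ the set
$Z_s=\{|\phi_s|\leq\kappa\}$, with the form $d^c\phi_s=-d\phi_s\circ J$, is a
Stein cobordism. Let $V$ be the compact space obtained from $Z_s$ by putting
back the neighbourhoods of the $p_j$.

The resolution graph of a quasihomogeneous normal surface singularity is
star-shaped. We assume that the central curve is rational, write $-b$ for its
selfintersection, and let $\nu$ be the number of arms. The condition
$b\geq\nu$ says that the singularity is rational with reduced fundamental
cycle. Our result is the following.

\begin{theorem*}
Let $X_0$ be a quotient surface singularity, or a quasihomogeneous singularity
with $b\geq\nu$ and $\nu\leq4$. Every exact cobordism from a disjoint union,
possibly empty, of links of normal surface singularities to the link of $X_0$
is equivalent to $Z_s$ for a fibre $X_s$ of a deformation of $X_0$.

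There is a decomposition $V=A\cup B$, in which $B$ is a regular neighbourhood
of some rational curves and the singular points, and $A$ is a bundle over a
planar surface whose fibre is a sphere with at most four holes. The
intersection $M=A\cap\partial V$ is a Waldhausen manifold.

The first assertion fails for $b=\nu=5$.
\end{theorem*}

A nearby fibre of any deformation yields an exact cobordism, so the theorem
describes the topology of all fibres. For a smoothing of a cyclic quotient the
decomposition is Balke's. As a corollary, a quotient singularity deforms to
given singularities if and only if there is an exact cobordism between the
links. Our equivalences need not fix the boundary, and for $b<\nu$ we treat
only quotient singularities.

Partial results on Stein cobordisms between lens spaces were obtained by
Etnyre and Roy \cite{ER}, and restrictions on exact orbifold fillings by
Gironella and Zhou \cite{GZ}. For fillings of further star-shaped links see
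\cite{CP}. Fillings which are not Milnor fibres were found by Plamenevskaya
and Starkston \cite{PS}. Li and Ning \cite{LN} deform connected symplectic
divisors of negative logarithmic Kodaira dimension to complex ones. Our
divisors are disconnected in general, and the symplectic form has to stay
exact on their complement throughout the deformation.

The method of capping and looking for a ruling goes back to McDuff
\cite{McDuff} and is used in \cite{Lisca,OO,BO}. The cuspidal class in case
(III) below comes from \cite{OO,BO}. We also use McLean's description of
contact boundaries by logarithmic poles \cite{McLean}, Zhang's numerical
blowing down \cite{Zhang}, and Pinkham's construction of deformations
\cite{Pinkham2}.

In Section~2 we close up the cobordism, and in Section~3 we find a ruling.
Section~4 turns the ruling into a deformation of $X_0$. The decomposition is
read off in Section~5, and Section~6 contains the example with five arms.

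\section{Construction of the Compactification}

Fix a grading of $X_0$. For a cyclic quotient take the one whose central curve
is the first curve of the minimal resolution. Form the weighted projective
closure of $X_0$ and resolve its singular points at infinity. The curve $D$ at
infinity is star-shaped, and its central curve $S$ has $S^2=b-\nu$. An arm of
type $n_i/q_i$ in the resolution gives an arm of type $n_i/(n_i-q_i)$ in $D$
(cf.~\cite{Pinkham2}). While $S^2>0$, blow up a point of $S$ on an arm, or any
point of $S$ if there is no arm, and add the new curve to $D$. Let
$S_1,S_2,\ldots$ be the neighbours of $S$.

A non-cyclic quotient singularity has three arms with $\sum1/n_i>1$
\cite{Brieskorn}. Hence one of the following cases occurs. In each we define a
divisor $c$.
\begin{enumerate}
\item[(I)] $S^2=0$, and $S$ has at most four neighbours. Put $c=S$.
\item[(II)] $S^2=-1$, there are three arms, the first consists of $S_1$ alone,
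and $S_1^2=S_2^2=-2$. Put $c=S_1+2S+S_2$.
\item[(III)] $S^2=-1$, and the arms are $[2],[3],[6-d]$ with
$d\in\{1,2,3\}$, or $[2],[3],[3,2]$. In the latter case put $d=3$ and call the
last curve $Q$. Put $c=6S+3S_1+2S_2+S_3$.
\end{enumerate}
The divisor $c$ is non-negative on every component of $D$. With $K$ the
canonical class, we have $c^2=0$ and $K\cdot c=-2$ in (I) and (II), and
$c^2=-K\cdot c=d$ in (III).

Let $P$ be the $\bbQ$--divisor on $D$ which has coefficient $1$ at $S$ and is
orthogonal to the arms. Its coefficients and its square are positive. Since
the arms are negative definite, there is also a divisor $H_D$ on $D$ with
positive coefficients and positive degree on every component.

On an almost complex $4$--manifold $(X,J)$, a {\em curve} is a compact
irreducible $J$--holomorphic curve. A {\em configuration} is a finite union of
embedded curves whose only singularities are transverse double points. A class
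is {\em effective} if it is a sum, possibly empty, of classes of curves, and
{\em nef} if it is non-negative on all curves. We identify homology and
cohomology.

Let $\Lambda=\sum m_iG_i$ be a real divisor on a configuration. Write $G_i$ as
the transverse zero set of a section $\sigma_i$ of a Hermitian line bundle,
with complex linear derivative along $G_i$. If $J$ is integrable near $G_i$ we
may take $\sigma_i$ holomorphic there. With unitary connections, put
\[ \phi_\Lambda=-\frac1{2\pi}\sum m_i\log|\sigma_i|,\qquad
   \theta_\Lambda=-\frac1{2\pi}\sum m_i\,
   \mathrm{Im}\frac{\nabla\sigma_i}{\sigma_i}. \]
Then $d\theta_\Lambda$ extends to a smooth form in the class $\Lambda$. A
function $\phi$ and a $1$--form $\lambda$ on the complement are {\em of type
$\Lambda$} if $d\phi-d\phi_\Lambda$ and $\lambda-d^c\phi$ are bounded. This
does not depend on the choices. The pair $(\phi_\Lambda,\theta_\Lambda)$ is of
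type $\Lambda$, because $\nabla^{0,1}\sigma_i=O(|\sigma_i|)$. If no $m_i$
vanishes, then $|d\phi|\to\infty$ at the configuration.

Suppose that $X$ is closed and contains $D$ and a disjoint negative definite
configuration $E$. We call $J$ {\em admissible} if $D\cup E$ is holomorphic
and $J$ is tamed by a symplectic form $\omega$ of class
\[ \Lambda=\sum x_iD_i-\sum y_jE_j,\qquad x_i>0. \]
Then all $y_j$ are positive, since $\omega$ is positive on the $E_j$. It
follows that {\em every curve which is not in $E$ meets $D$}.

\begin{lemma}\label{liouville}
An admissible $J$ determines an equivalence class $Z(J)$ of exact cobordisms,
and $Z(J)$ is constant along paths of admissible structures.
\end{lemma}

\begin{proof}
Adding a smooth form to $\theta_\Lambda$, we get a pair $(\phi,\lambda)$ of
type $\Lambda$ with $d\lambda=\omega$. The Liouville field is $v_0+v_1$, where
$\omega(v_0,\cdot)=d^c\phi$ and $v_1$ is bounded. For some $\delta,C>0$,
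\[ d\phi(v_0+v_1)=\omega(v_0,Jv_0)+d\phi(v_1)\geq\delta|d\phi|^2-C|d\phi|. \]
This is positive near $D\cup E$. So $\{|\phi|\leq\kappa\}$ is an exact
cobordism for large $\kappa$, which we take as $Z(J)$. For fixed $J$ the
triples $(\omega,\phi,\lambda)$ form a convex set. Along a path $J_t$ the same
$\omega$ serves for nearby $t$, and $(\phi,\lambda)$ can be chosen smoothly in
$t$. The estimate is uniform in compact families.
\end{proof}

We also need an integrable variant. Suppose that two strictly
plurisubharmonic functions on the complement of $D\cup E$ differ by smooth
functions from $\phi_{\Lambda_0}$ and $\phi_{\Lambda_1}$, possibly after
blowing up over $D\cup E$, with coefficients positive over $D$ and negative
over $E$. Their convex combinations have no critical points near $D\cup E$.
So they define equivalent cobordisms, and, if defined only near $D$ or $E$,
contactomorphic level sets. The function $\phi_s$ is of this kind on a
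resolved compactification of $X_s$.

From now on let $Z$ be a cobordism as in the theorem. Let $E$ be the union of
the exceptional curves in the minimal good resolutions of the singularities at
its inner boundary.

\begin{lemma}\label{capping}
There is a closed manifold $X$ with an admissible $J$, integrable near
$D\cup E$, such that $Z$ represents $Z(J)$.
\end{lemma}

\begin{proof}
Choose $H_E>0$ on $E$ with negative degree on every component. Near $D$ and
$E$, in the complex surfaces from which they come, $\calO(H_D-H_E)$ has a
metric of positive curvature. This gives a K\"ahler form $dd^c\phi$, where
$\phi-\phi_{H_D-H_E}$ is smooth. By the preceding remark, the level sets of
$\phi$ near $D$ and near $E$ are the contact manifolds bounding $Z$. Multiply
$\phi$ by a large constant near $D$ and a small one near $E$. Then the two
neighbourhoods can be glued to $Z$ through pieces of symplectizations, so that
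$\lambda$ continues as $d^c\phi$. Extend their complex structures to a tame
$J$. The cobordism $\{|\phi|\leq\kappa\}$ is $Z$ with collars added along the
Liouville flow.
\end{proof}

We use two consequences of Taubes' theorems \cite{Taubes} and the wall
crossing formula \cite{LL}. They hold for every tamed $J$ on a closed
connected $4$--manifold (cf.~\cite[\S2]{Zhang}).
\begin{enumerate}
\item[(T1)] If $b^+>1$, then $K$ is effective.
\item[(T2)] Let $b^+=1$ and $b_1=0$. If $a^2-K\cdot a\geq0$ and $K-a$ is not
effective, then $a$ is effective. If the inequality is strict, there is an
effective cycle of class $a$ through every point.
\end{enumerate}

\begin{lemma}\label{genus}
We have $b^+(X)=1$ and $H_1(X;\bbZ)=0$. For any tamed structure on $X$, if $a$
is nef and $W\neq0$ is an effective cycle with $a\cdot(K+W)<0$, then
$W^2+K\cdot W<0$.
\end{lemma}

\begin{proof}
The class $c$ is nef and $K\cdot c<0$, so $b^+=1$ by (T1). The same applies to
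a connected finite covering of $X$, since $D$ is simply connected. A
non-trivial covering would contain two disjoint copies of $D$, each supporting
a class of positive square. Hence there is none, and $H_1=0$.

If $W^2+K\cdot W\geq0$, then $K+W$ is effective by (T2), as $-W$ has negative
area. This contradicts $a\cdot(K+W)<0$.
\end{proof}

Suppose that $W^2+K\cdot W<0$ holds for all reduced $W\neq0$ on some finite
union of curves. By the adjunction formula this union is a configuration of
spheres whose graph has no cycles. Moreover, the lemma with $a=c$ and Artin's
criterion show that the singularities resolved by $E$ are rational. In
particular $E_j^2\leq-2$.

\begin{lemma}\label{local}
Let $T$ be a finite union of curves, and let $\omega$ tame $J$.
\begin{enumerate}
\item[(a)] Suppose that $J$ is integrable near a union $T_0$ of components,
and that $T$ has only transverse double points outside $T_0$. Then $J$ can be
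made integrable near $T$ by a deformation through $\omega$--tame structures
which is constant near $T_0$ and keeps $T$ holomorphic.
\item[(b)] If $T$ is a configuration, then near $T$ there is a closed taming
form with any prescribed positive areas on the components.
\end{enumerate}
\end{lemma}

\begin{proof}
In the Cayley coordinate $J'\mapsto(J+J')^{-1}(J-J')$ the $\omega$--tame
structures form a convex set, and preserving a given $J$--complex subspace is
a linear condition. So we can interpolate by cutoff functions.

At a double point choose a chart in which the branches are the holomorphically
parametrized axes of $\bbC^2$. The standard structure agrees with $J$ at this
point, and we interpolate to it nearby. Along the remaining smooth part of $T$
choose a holomorphic structure on the normal bundle, and a tubular
neighbourhood with complex linear derivative along $T$. Take both to be
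holomorphic for $J$ near $T_0$ and the double points. The resulting complex
structure agrees with $J$ along this part of $T$, and we interpolate again.

For (b) take $\eps\omega+\sum p_i^*\tau_i$. Here $p_i$ is a tubular projection
onto the $i$-th component with complex kernel along it, and $\tau_i\geq0$ is a
$2$--form of suitable area vanishing near the double points.
\end{proof}

\section{Construction of the Ruling}

Let $T\supseteq D\cup E$ be a configuration. A {\em ruling} of $(X,T)$ is a
smooth map $\pi:X\to S^2$, with finitely many {\em special} fibres, together
with the following data. Near the special fibres we are given a complex
structure in which $\pi$ and $T$ are holomorphic. Away from them $\pi$ is,
compatibly, a smooth bundle of Riemann spheres. Each component of $T$ either
lies in a special fibre or is {\em horizontal}. Horizontal components are
required to be pairwise disjoint and positively transverse to the other
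fibres.

An almost complex structure is {\em adapted} if it induces these data and the
orientation, and makes $T$ holomorphic. The choices at each point form a
contractible set. Therefore a path of rulings lifts to a path of adapted
structures with prescribed ends.

\begin{lemma}\label{ruling}
Let $J$ be tamed by $\omega$, and let $f$ be a nef class with $f^2=0$ and
$K\cdot f=-2$. Then $f$ is the class of an embedded holomorphic sphere.

Suppose further that $J$ is integrable near $D\cup E$, and that the components
$G$ of $T$ with $f\cdot G>0$ are disjoint and have $f\cdot G=1$, except
possibly for one component of $D$ with $f\cdot G=2$. Then $J$ deforms, through
$\omega$--tame structures keeping $T$ holomorphic, to a structure adapted to a
ruling with fibre class $f$.
\end{lemma}

\begin{proof}
(Compare \cite{McDuff,LZ}.) As $f\cdot(K-f)<0$, there is by (T2) an effective
cycle of class $f$ through every point. Call its support a fibre. The class
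$f$ is primitive, because $K$ is characteristic. The form on $f^\perp$ is
negative semidefinite with radical $\bbZ f$. By comparing areas, a proper
non-zero subcycle therefore has negative square. Hence fibres are connected.

A curve orthogonal to $f$ which meets a fibre lies in it. So distinct fibres
are disjoint, and at most $b_2(X)$ of them are reducible. By
Lemma~\ref{genus} the reducible fibres are trees of spheres and the others are
embedded spheres. The latter fibre their neighbourhoods smoothly, by automatic
transversality \cite{MS}.

By Lemma~\ref{local} make $J$ integrable near all reducible fibres and all
fibres which contain components of $T$. The class $f$ stays nef. If new
reducible fibres appear, repeat the step; this happens at most $b_2(X)$ times.
A reducible fibre contains a $(-1)$--curve, since $K\cdot f<0$, and successive
contractions turn it into a smooth rational curve of square zero. Thus it is a
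fibre of a proper holomorphic map from a neighbourhood to a disk.

The space of fibres is now a closed surface. It is a sphere, as it is covered
by a component of $D$. A component with $f\cdot G=2$ is a branched double
covering of it and has two branch points. Treat the two corresponding fibres
in the same way, repeating the previous step if necessary.
\end{proof}

In cases (I) and (II) we apply this with $T=D\cup E$ and $f=c$. The horizontal
curves are at most four sections in case (I). In case (II) they are the
bisection $S_3$ and at most one section.

In the rest of this section we consider case (III), where the fibre class has
to be found in the interior. We use only that $J$ is tamed, and integrable
near $D\cup E$. The lattice $c^\perp$ is negative definite, so the curves
orthogonal to $c$ are linearly independent. They are $S,S_1,S_2$ and the
curves disjoint from the support of $c$. Let $N\supseteq E$ be the union of
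the latter. By Lemma~\ref{genus}, applied to reduced cycles on $N$ or
$N\cup Q$, the union $T=D\cup N$ is a configuration.

\begin{lemma}\label{primitive}
The components of $N$ span a primitive sublattice of $H_2(X;\bbZ)$.
\end{lemma}

\begin{proof}
Otherwise $H_1(X\setminus N)$, which is the cokernel of
$H_2(X)\to H^2(N)$, is non-zero. Then $X\setminus N$ has a non-trivial
connected finite covering. Make $J$ integrable near $N$, extend the covering
over $N$ as a normal complex space, and resolve it. We get a closed almost
complex manifold $X'$, in which the preimage $N'$ of $N$ is negative definite.

As in Lemma~\ref{capping}, a line bundle on $X'$ has a curvature form which is
positive near $N'$. A small multiple of it, added to the pullback of $\omega$,
tames the structure of $X'$. The support of $c$ lifts to several disjoint
copies. These give orthogonal nef classes of positive square which are
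negative on $K$, contradicting (T1).
\end{proof}

We now blow down numerically. Suppose that pairwise orthogonal classes
$e_i\in c^\perp$ with $e_i^2=K\cdot e_i=-1$ have been chosen. Denote by a bar
the projection onto their orthogonal complement $\close{H}$. If a curve
$G\perp c$ has $\close{G}^2=\close{K}\cdot\close{G}=-1$, we may {\em contract}
it, that is, take $\close{G}$ as the next class $e_i$. By induction, for
distinct curves $G,G'$ which have not been contracted, $\close{G}-G$ is a sum
of contracted curves, and
\begin{equation}\label{numerical}
\close{G}\cdot\close{G'}\geq0,\qquad
\close{G}^2+\close{K}\cdot\close{G}\geq G^2+K\cdot G\geq-2 .
\end{equation}

First contract $S,S_1,S_2$. By (T2) the class $K+c$ is effective, and its
components are orthogonal to $c$. If $\close{K}+c\neq0$, then
$\close{K}\cdot(\close{K}+c)=(\close{K}+c)^2<0$. So some component has
$\close{K}\cdot\close{G}<0$, and by \eqref{numerical} it can be contracted.
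Continue until $\close{K}=-c$.

Since $K^2=10-b_2(X)$, the unimodular lattice $\close{H}$ now has rank $10-d$.
The complement of $c$ in it is even and definite, of rank $9-d$ and
determinant $d$. It is thus the root lattice $E_{9-d}$ \cite{CS}, and
$(\close{H},c)$ is the Picard lattice of a del Pezzo surface of degree $d$
with its anticanonical class.

In a standard basis $h,\eps_1,\ldots,\eps_{9-d}$, the roots
$\eps_i-\eps_{i+1}$ and $h-\eps_1-\eps_2-\eps_3$ form a base. Call the
elements of the Weyl orbit of $h-\eps_1$ {\em conic classes}. They have square
$0$ and product $2$ with $c$. They are non-negative on all $\ell\in\close{H}$
with $\ell^2=-1$ and $c\cdot\ell=1$, as one sees on the del Pezzo surface. For
each base $\Delta$ there is a conic class $f_\Delta$ which is $1$ on one
element of $\Delta$ and $0$ on the others.

Let $R$ be the set of classes $\close{G}$ of the components of $N$ which have
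not been contracted. By \eqref{numerical} these are independent roots with
non-negative mutual products.

\begin{lemma}\label{conic}
\begin{enumerate}
\item[(a)] A conic class which is non-negative on $R$ is nef.
\item[(b)] If $v\in\close{H}\otimes\bbR$ is orthogonal to $c$ and $R$, there
is a base $\Delta\supseteq R$ with $f_\Delta\cdot v\leq0$, strictly if
$v\neq0$.
\item[(c)] There is a nef conic class $f$ whose horizontal curves in $T$ are
the bisection $S_3$ and at most one section in $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $c\cdot G=0$, then $\close{G}\in R\cup\{0\}$. If $c\cdot G>0$, then by
\eqref{numerical} either $\close{G}^2\geq0$, and the light cone lemma applies,
or $\close{G}^2=-1$ and $c\cdot\close{G}=1$.

(b) By Lemma~\ref{primitive} every root in $\bbQ R$ lies in $\bbZ R$, so these
roots form a system with base $R$. Choose $v'$ near $v$ and generic among the
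vectors orthogonal to $c$ and $R$. Choose $w$ positive on $R$. For small
$\eps>0$, the roots positive on $v'+\eps w$ have a base $\Delta$ which
contains $R$, and $v$ is non-negative on $\Delta$. The inverse Cartan matrix
has positive entries. Hence $v$, if non-zero, is a combination of $\Delta$
with negative coefficients.

(c) We have $f_\Delta\cdot S_3=f_\Delta\cdot c=2$. If $Q$ is absent, any
$f_\Delta$ with $\Delta\supseteq R$ will do. Otherwise write
$\close{Q}=c/3+w+v$ with $w\in\bbQ R$ and $v$ orthogonal to $c$ and $R$. By
\eqref{numerical} the vector $w$ is non-negative on $R$, so its coefficients
are non-positive. With $\Delta$ from (b) we obtain
$0\leq f_\Delta\cdot Q\leq2/3$. Thus $f_\Delta\cdot Q=0$.
\end{proof}

So Lemma~\ref{ruling} applies in all three cases. Either $f\cdot T\leq3$, or
we are in case (I) with four sections.

\section{Construction of the Deformation}

\begin{lemma}\label{integrable}
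The ruling can be deformed to one which has an integrable adapted structure.
If there are four sections, we can arrange that their points on $S$ have the
same cross ratio as in the closure of $X_0$.
\end{lemma}

\begin{proof}
Let $f\cdot T\leq3$. Choose a complex structure on the base which extends the
given one near the special values. Away from these values, the horizontal
curves reduce the structure group from $\mathrm{PGL}_2(\bbC)$ to the
stabilizer of a set of at most three points, a complex Lie group. The
reduction is holomorphic over punctured disks around the special values, and
so defines a $(0,1)$--connection there. Shrink the disks and extend the
connection by a partition of unity. Over a Riemann surface every
$(0,1)$--connection is integrable. The associated sphere bundle thus acquires
the required complex structure.

Now let $S_1,\ldots,S_4$ be four sections. Let $y$ be the fibre coordinate
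which is $0,1,\infty$ on the first three. Then $S_4$ is the graph of a smooth
map $\rho:S^2\to\bbP^1$, holomorphic near the special values. Let
$\Sigma_1=\rho^{-1}\{0,1,\infty\}$, and let $\Sigma_0$ consist of the other
special values.

If $\Sigma_1$ is empty, then $\rho$ is homotopic in
$\bbP^1\setminus\{0,1,\infty\}$ to any constant $\rho_1$. Otherwise remove
small disks around $0,1,\infty$ and their preimages. What remains is a map of
compact oriented surfaces, of positive degree, which is an orientation
preserving covering on the boundary. By Edmonds' theorem \cite{Edmonds} such a
map is homotopic, relative to the boundary, to a pinch followed by a branched
covering. A pinch collapses a subsurface with one boundary circle. Our domain
is planar, so the pinch is trivial. We get a homotopy $\rho_t$ to a branched
covering $\rho_1$, constant near $\Sigma_1$ and with
$\rho_t^{-1}\{0,1,\infty\}=\Sigma_1$.

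After isotopies of the target and the domain, $\rho_1$ has the prescribed
value at $\pi(S)$ and is holomorphic near $\Sigma_0$. We may then take all
$\rho_t$ holomorphic near $\Sigma_0$. Give the base a complex structure,
extending the given one near the special values, for which $\rho_1$ is
holomorphic.

Near a fibre over $\Sigma_0$ the surface $X$ is an iterated blowing up of the
product of a disk with the $y$--line. Indeed, a reducible fibre always
contains a $(-1)$--curve meeting at most one of $S_1,S_2,S_3$, because a
$(-1)$--curve of multiplicity one is never the only one. Move the centres
lying over the point of $S_4$ by the translation $y\mapsto y+\rho_t-\rho$. Fix
those over $0,1,\infty$, and move the others by constant translations so as to
avoid collisions. Leave the fibres near $\Sigma_1$ unchanged. This gives a
smooth family of manifolds with configurations and rulings, in which $S_4$ is
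the graph of $\rho_t$. The last member is holomorphic. Trivializing the family
finishes the proof.
\end{proof}

The resulting complex surface is ruled over $\bbP^1$, hence rational and
projective. It remains to control the symplectic forms. Part (a) of the next
lemma is the construction of Thurston and Gompf \cite{Gompf}, and part (b) is
a version of the inflation of Lalonde and McDuff.

\begin{lemma}\label{forms}
\begin{enumerate}
\item[(a)] Let $J$ be adapted to a ruling with fibre class $f$. If a real
class $a$ is positive on all components of fibres, then $a+tf$ contains a
taming form for large $t$.
\item[(b)] Let $\omega$ tame $J$. Let $\Lambda$ be an embedded holomorphic
sphere of square zero, or a divisor on a configuration with positive
coefficients and positive degree on each component. Then $[\omega]+t\Lambda$
contains a taming form for every $t\geq0$.
\end{enumerate}
\end{lemma}

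\begin{proof}
(a) Let $\eta$ represent $a$. Near each fibre there is a form $\eta+d\beta_k$
which tames $J$ on $\ker d\pi$. This is clear for smooth fibres. For reducible
ones it follows from Lemma~\ref{local}(b), applied to a local K\"ahler form.
Take a partition of unity $\chi_k$ on the base. Then
$\eta+d\sum(\chi_k\circ\pi)\beta_k$ still tames $J$ on $\ker d\pi$. Add a
large multiple of the pullback of an area form.

(b) In the first case add the pullback of a non-negative bump form under the
local fibration by holomorphic spheres. In the second, Lemma~\ref{local}(b)
gives a taming form $d\alpha$ near the configuration with
$(\phi_\Lambda,\alpha)$ of type $\Lambda$. Let $\chi$ increase from $0$ to $1$
on a distant interval, with $\chi'\leq\delta$. The form
\[ \tau=d\bigl(\chi(\phi_\Lambda)\alpha\bigr)
       =\chi\,d\alpha+\chi'\,d\phi_\Lambda\wedge\alpha \]
extends to a closed form of class $\Lambda$. Since $\alpha-d^c\phi_\Lambda$ is
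bounded, completing the square gives
$(d\phi_\Lambda\wedge\alpha)(v,Jv)\geq-C|v|^2$. So $\omega+t\tau$ tames $J$
for small $\delta$.
\end{proof}

\begin{lemma}\label{path}
The structure $J$ of Lemma~\ref{capping} is joined by a path of admissible
structures to that of a rational projective surface.
\end{lemma}

\begin{proof}
Lemmas~\ref{ruling}, \ref{integrable} and \ref{forms}(a) give a path from $J$
to a rational surface, tamed by forms in classes $[\omega]+tf$ with $t\geq0$.
In cases (I) and (II) we have $f=c$, and we are done. Consider case (III).

{\em Step 1: we can assume that all curves orthogonal to $c$, for all
structures on the path, lie in $T$.} By Lemma~\ref{genus} any other such curve
$G$ is an embedded sphere of negative square. If $G^2=-1$, then by (T2) its
class is effective for the original $J$. It is then a sum of components of
$T$, which gives $G^2\geq0$. Therefore $G^2\leq-2$.

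We first treat the complex end of the path. If $T'$ is a configuration on a
ruled complex surface with $f\cdot T'\leq3$, then $H^2(\Theta(-\log T'))=0$.
Indeed, the dual space is $H^0(\Omega^1(\log T')\otimes K)$, and on a general
fibre this bundle is an extension of line bundles of degrees $-2$ and
$f\cdot T'-4$. So the pair $(X,T)$ has a smooth versal deformation
\cite{Kawamata}, which is versal at all nearby points.

Extend the path to a very general member of this family. A negative curve of
that member persists in the nearby members, as the relative Douady space has
countably many components. Suppose that it contains a curve $G$ as above.
Lemma~\ref{conic}(c), applied to this surface, gives a ruling with
$f\cdot(T+G)\leq3$. The sequence
\[ 0\to\Theta(-\log(T+G))\to\Theta(-\log T)\to\calO_G(G)\to0 \]
then shows that $H^1(\Theta(-\log T))$ maps onto $H^1(\calO_G(G))\neq0$. So
$G$ does not persist, a contradiction.

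Now neither end has such curves. Perturb the interior of the path generically,
away from $T$. Simple spheres outside $T$ with $c_1\leq0$ then form a manifold
of dimension $2c_1-1<0$ \cite{MS}, so there are none.

{\em Step 2: every structure $J_t$ on the new path is admissible.} The curves
orthogonal to $c$ are those of $J$. Hence $\close{H}$, $R$ and
Lemma~\ref{conic}(a) remain valid for $J_t$. Let $\mathcal{C}$ be the convex
cone spanned by the classes $\Lambda$ of Lemma~\ref{forms}(b). It contains
$H_D$ and, by Lemma~\ref{ruling}, all nef conic classes.

We claim that $\mathcal{C}$ maps onto the quotient of $H_2(X;\bbR)$ by the
span of the components of $D\cup E$. If so, we can move any taming class into
this span, and then make its coefficients on $D$ positive by adding a multiple
of $H_D$.

If the claim fails, there is a class $u\neq0$, orthogonal to $D\cup E$ and
non-negative on $\mathcal{C}$. We show that $u$ is orthogonal to $N$. A
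component $G$ of $N$ outside $E$ meets $D$, because $J$ is admissible. So $Q$
is present and $G$ meets $Q$. Then $mH_D+G\in\mathcal{C}$ for large $m$, and
$u\cdot G\geq0$.

By \eqref{numerical} and the index theorem $\close{Q}^2=-1$. Thus $\close{Q}$
is the class of a line on a cubic surface, and $c-\close{Q}$ is a conic class.
Reflect it in elements of $R$ on which it is negative, as long as possible. We
reach a nef conic class $f'=c-Q-W$, with $W$ effective and supported on $N$.
Since $f'\cdot G\geq0$, the cycle $W$ contains $G$. Now
$0\leq u\cdot f'=-u\cdot W$ forces $u\cdot G=0$.

So $u$ lies in $\close{H}\otimes\bbR$ and is orthogonal to $c$ and $R$. By
Lemma~\ref{conic} it is negative on a nef conic class. This contradiction
proves the claim.
\end{proof}

\begin{lemma}\label{rees}
Let $X$ carry the complex structure at the end of this path. Contracting $E$
in $X\setminus D$ gives a fibre $X_s$ of a deformation of $X_0$, and $Z$ is
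equivalent to $Z_s$.
\end{lemma}

\begin{proof}
The curves orthogonal to $P$ are those of $E$ and of the arms. They contract
to rational singularities of a projective surface $\close{X}$. On it $S$ is
ample by Nakai's criterion, and $H^1(\calO_{\close{X}})=0$.

The $\bbQ$--divisor $P|_S$ is determined, up to linear equivalence and
automorphisms of $S$, by the graph of $D$ and, for four arms, the cross ratio.
It is therefore the same as for $X_0$. Put $L_m=\calO_S(\lfloor
mP|_S\rfloor)$. By \cite{Pinkham1} the ring of $X_0$ is
$\bigoplus_{m\geq0}H^0(L_m)$, and $H^1(L_m)=0$ for $m\geq0$ because $X_0$ is
rational. The sequences
\[ 0\to\calO_{\close{X}}((m-1)S)\to\calO_{\close{X}}(mS)\to L_m\to0 \]
give inductively $H^1(\calO_{\close{X}}(mS))=0$ for $m\geq0$.

Let $\mathcal{R}=\bigoplus_{m\geq0}H^0(\calO_{\close{X}}(mS))$, and let $s$ be
the section of degree one defining $S$. Then $\mathcal{R}/(s)$ is the ring of
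$X_0$. The map $s:\mathrm{Spec}\,\mathcal{R}\to\bbC$ is flat, and its other
fibres are $\close{X}\setminus S$ (cf.~\cite{Pinkham2}).

For large $m$ the class $mP+H_D-H_E$ is ample on $X$. Use a K\"ahler form in
this class, and its potential, in Lemma~\ref{liouville}. By the remark after
that lemma the resulting cobordism is equivalent to $Z_s$. By
Lemmas~\ref{liouville}, \ref{capping} and \ref{path} it is equivalent to $Z$.
\end{proof}

\section{Plumbing graph of $M$}

The projective surface $X$ has a holomorphic ruling with $f\cdot(D+E)\leq4$.
Let $\Phi$ be the union of the reducible fibres, the fibres tangent to $D$
and, in case (I), the fibre $S$. Let $C_s$ be the image of
$(\Phi\cup E)\setminus D$ in $X_s$. Take a regular neighbourhood $B$ of
$C_s\cap V$, and put $A=\close{V\setminus B}$.

Then $A$ is the complement in $X$ of a regular neighbourhood of
$D\cup E\cup\Phi$. The ruling makes it a bundle over a planar surface, whose
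fibre is a sphere with $f\cdot(D+E)$ holes. In case (I) with at most three
sections the bundle is trivial. The manifold $M=A\cap\partial V$ is the part
over $D$ of the boundary of this neighbourhood, hence a Waldhausen manifold.
In case (I) the curve $D\cup\Phi$ has normal crossings. The plumbing graph of
$M$ (cf.~\cite{Neumann}) is then the graph of $D$, with the signs of the
weights reversed and an arrow for each intersection with a further component
of $\Phi$.

Let us see how this contains Balke's theorem. For $X_0=\bbC^2/\Gamma(n,q)$,
the curve $D$ is a chain $S,S_1,C_1,\ldots,C_{e-2}$ with selfintersections
$0,-1,-a_1,\ldots,-a_{e-2}$. Choose $J$ in Lemma~\ref{capping} generic outside
the two caps. The cap around $D$ lies in a toric surface, and contains no
negative curves outside $D$. So all negative spheres outside $D\cup E$ are
$(-1)$--curves.

A reducible fibre can be contracted onto the component which meets $S_1$.
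Curves disjoint from $D$ lie in $E$ and have square at most $-2$. Hence the
only reducible fibre is the one containing the $C_i$, and $A$ is the product
of an annulus with a disk.

The rest of this fibre consists of trees attached to the $C_i$, each beginning
with a $(-1)$--curve and continuing in $E$. A curve of such a tree cannot be
contracted before the curves between it and $C_i$. At a branching it would
thus still have three neighbours when contracted, which is impossible in a
fibre. So each tree is a chain with selfintersections $-1,-b_1,\ldots,-b_m$.
It gives a component $(D^2\times D^2)/\Gamma(n',q')$ of $B$, where
$n'/q'=[b_1,\ldots,b_m]$, attached along the image of
$\partial D^2\times D^2$.

If $X_s$ is smooth, these components are ordinary $2$--handles. Blowing down
their $(-1)$--curves turns $a$ into a chain $k$ representing zero, and their
number is $\sum(a_i-k_i)$.

We have proved the following.

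\begin{theorem}\label{main}
Let $X_0$ be a quotient surface singularity, or a quasihomogeneous singularity
with $b\geq\nu$ and $\nu\leq4$. Let $Z$ be an exact cobordism from the links
of normal surface singularities $Y_1,\ldots,Y_k$, $k\geq0$, to the link of
$X_0$. Then $Z$ is equivalent to $Z_s$ for a fibre $X_s$ of a deformation of
$X_0$. The singular points of $X_s$ have the resolution graphs of the $Y_j$.

Moreover $V=A\cup B$ as above, where $A$ is a bundle over a planar surface
whose fibre is a sphere with at most four holes, and $M=A\cap\partial V$ is a
Waldhausen manifold. If $X_0$ is a cyclic quotient, then $A$ is the product of
an annulus with a disk, and the components of $B$ are cyclic quotients of
$2$--handles.
\end{theorem}

\begin{cor}
A quotient surface singularity $X_0$ deforms to a surface whose singular
points are exactly $Y_1,\ldots,Y_k$ if and only if there is an exact cobordism
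from their links to the link of $X_0$. For a rational double point $X_0$, such
a cobordism exists if and only if the disjoint union of the resolution graphs
of the $Y_j$ is a full subgraph of the Dynkin diagram of $X_0$.
\end{cor}

\begin{proof}
On a nearby fibre of any deformation, intersected with a Milnor ball, the
function $|z|^2+\eps\sum\log|z-p_j|^2$ defines a Stein cobordism. Conversely,
apply Theorem~\ref{main}. The singular points of $X_s$ are quotient
singularities \cite{EV}, and so are determined by their graphs
\cite{Brieskorn}. The last assertion follows from Grothendieck's description
of the deformations of rational double points (cf.~\cite{Slodowy}).
\end{proof}

\section{A Cobordism with Five Arms}

We use the theory of de Jong and van Straten \cite{JS}. Let $C$ be a plane
curve with smooth branches, carrying weights $l_i$. Blow up $l_i$ points,
possibly infinitely near, on the $i$-th branch, among them all intersection
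points. Delete the strict transform, and contract the exceptional curves which
do not meet it. The result is denoted by $X(C,l)$. By
\cite[Theorem~4.4]{JS}, every $1$--parameter deformation of the singularity
$X(C,l)$ has fibres $X(C_s,l_s)$, obtained by moving the branches and the
points on them.

Let $X_0=X(C,l)$, where $C$ has four branches $y=\gamma_ix^4$, and the weights
$8,8,8,10$ are concentrated at the origin. This singularity is
quasihomogeneous with $b=\nu=5$. Its arms are chains of $(-2)$--curves of
lengths $3,3,3,3,5$. So $S^2=0$, and the arms of $D$ are
$[4],[4],[4],[4],[6]$.

\begin{theorem}
There is an exact cobordism $Z$ from four copies of the link of
$\bbC^2/\Gamma(3,1)$ to the link of $X_0$ which is not orientation preservingly
diffeomorphic to the cobordism of the general fibre of any $1$--parameter
deformation of $X_0$.
\end{theorem}

\begin{proof}
Consider the graphs of $(f_1,\ldots,f_4)=(0,x,2x-1,3x-1)$. The pairs $12$ and
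$34$ cross over one value of $x$, and the pairs $13$ and $24$ over another.
The pairs $14$ and $23$ cross separately. Exchanging $f_3$ and $f_4$ gives a
second arrangement. Place the two arrangements over disjoint disks with
centres $x_1,x_2$.

Let $c_1,\ldots,c_4,\infty$ be the five points on $S$ for $X_0$. In the
configuration space of four ordered points, the loops over the two boundary
circles are homotopic to those given by $c_i(x-x_1)(x-x_2)$. So the $f_i$
extend smoothly to $\bbC$, without further crossings, with $f_i=c_ix^2$ near
infinity.

The graphs close up to sections $S_1,\ldots,S_4$ of the Hirzebruch surface
$\mathbb{F}_2$. Let $S_5$ be its negative section and $S$ the fibre at
infinity. Blow up the twelve crossings, and the points of $S_5$ on the four
fibres with two crossings. The resulting manifold $X$ contains $D$. The strict
transforms $E_j$ of these four fibres have square $-3$ and are disjoint from
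$D$, and all other components of fibres meet $D$.

By Lemma~\ref{forms}(a), with $a=mH_D-\sum E_j$ and $m$ large, an adapted $J$
is admissible. Let $Z=Z(J)$. Neighbourhoods of $D$ and $E$ can be identified
with their complex models by diffeomorphisms which are complex linear along
the curves. The convexity argument of Lemma~\ref{liouville} then shows that
the boundary carries the canonical contact structures.

Contract the fibres of $X$ onto the components which meet $S_4$. The total
exceptional classes $e_p$ form a diagonal basis of $\{S,S_4\}^\perp$. Let the
{\em type} of $p$ be the set of $i$ with $e_p\cdot S_i=1$. We have
$E_j=e_p-e_{p'}-e_{p''}$, where $(p,p',p'')$ has the types
\[ (125,12,5),\quad(125,12,5),\quad(135,13,5),\quad(235,23,5). \]
The four remaining classes have the types $13$, $23$, $135$, $235$. The
pattern of crossings is invariant under the Klein four-group, so $S_4$ could
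be replaced here by any of $S_1,S_2,S_3$.

Suppose that a deformation has the cobordism $Z$. Extend its branches
$y=g_i(x,s)$ to sections of $\mathbb{F}_4$ and perform the blowing ups. We get
a manifold $X'$ containing a copy of $D$, formed by these sections, the
negative section and the fibre at infinity. The complement of a neighbourhood
of $D$ is the resolved fibre (cf.~\cite[\S5]{JS}).

After an isotopy, the diffeomorphism of the cobordisms extends over the
neighbourhoods of $D$ and $E$. For $D$ this holds because it can be made to
preserve the Seifert fibration \cite{Waldhausen}; for $E$ see \cite{Bonahon}.
We obtain an isometry $H_2(X)\to H_2(X')$. After a change of sign and a
relabelling it preserves the components of $D$, with $S_4$ the negative
section of $X'$, and it preserves the $E_j$ up to sign.

The isometry takes each $e_p$ to a total exceptional class of $X'$. The sign
is positive, since on both sides these classes are positive on $\sum S_i$.
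Hence the points blown up in $X'$ have the types listed above. In each triple,
$p'$ and $p''$ are distinct points on the exceptional curve of $p$.

Now consider
\[ \mu=\frac{(g_3-g_5)(g_2-g_1)}{(g_1-g_5)(g_2-g_5)}. \]
The order of $g_i-g_j$ at a value of $x$ is the number of points over it whose
type contains $i$ and $j$. A point of type $125$ thus contributes a pole of
$\mu$, a point of type $12$ a zero, and the other points nothing. The zeros
and poles cancel in the first two triples. So numerator and denominator have
the same Weierstrass polynomial, and $\mu$ is a quotient of two units which
are holomorphic in $(x,s)$ at the origin.

Take the coordinate $y$ so that $g_5=0$. Over the third triple, $g_1$ and
$g_3$ have the same order, $g_1-g_3$ has higher order, and $g_2$ has lower
order. Hence $\mu=1$ there. In the same way $\mu=-1$ over the fourth triple.
Both values of $x$ tend to $0$ as $s\to0$, a contradiction.
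\end{proof}

\end{document}
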